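\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\pa}{\partial}

\begin{document}
\title[The nonlinear null condition]{Well-Posedness below the Smith--Tataru Exponent for Wave Equations with the Nonlinear Null Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every quasilinear wave equation $g^{\alpha\beta}(u,\pa u)\pa_\alpha\pa_\beta u=N(u,\pa u)$ in $2\le n\le5$ space dimensions which satisfies the nonlinear null condition is locally well-posed in $H^s\times H^{s-1}$ for some $s$ below the Smith--Tataru exponent. The gain depends only on $n$. This confirms, in the dimensions covered by the Smith--Tataru theorem, a conjecture made by Tataru in 2002 and previously proved for time-like minimal surfaces.

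Frequency truncation and summation over short time intervals give Strichartz estimates with a small loss. The main new result is that, under the null condition, the energy estimates tolerate such a loss.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background}
We consider the Cauchy problem for a real function $u$ solving
\begin{equation}\label{eq}
g^{\alpha\beta}(u,\pa u)\,\pa_\alpha\pa_\beta u=N(u,\pa u),\qquad (t,x)\in[0,T]\times\R^n .
\end{equation}
The functions $g$ and $N$ are smooth on an open set $\cO\subset\R\times\R^{1+n}$ containing the origin, whose points we write as $p=(p_*,p_0,\dots,p_n)$. We assume that $g$ is symmetric of signature $(-,+,\dots,+)$, that $g^{00}=-1$, and that $N(0)=0$. We put $u[t]=(u,\pa_tu)(t)$ and $\cH^s=H^s\times H^{s-1}$.

The energy method of Hughes--Kato--Marsden \cite{HKM} solves \eqref{eq} in $\cH^s$ for $s>\frac n2+2$. Strichartz estimates for rough metrics allowed Bahouri--Chemin \cite{BC}, Tataru \cite{T1,T3} and Klainerman--Rodnianski \cite{KR} to lower this exponent. Smith and Tataru \cite{ST} reached the range $s>s_n$, where
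\[
s_2=\frac{11}4,\qquad s_n=\frac{n+3}2\quad(n=3,4,5).
\]
Wang \cite{W1} gave a second proof for $n=3$. For general equations these exponents cannot be lowered when $n=2,3$, by the examples of Lindblad \cite{L} and Ohlmann \cite{O}. The same level of regularity has been reached for the sound waves in compressible flows with vorticity \cite{DLMS,W2,AZ,Z}.

The counterexamples rest on the self-steepening of a wave travelling in one null direction. The following condition rules this out.

\begin{definition}[\cite{T}]
Equation \eqref{eq} satisfies the nonlinear null condition if, for all $p\in\cO$ and $\Xi\in\R^{1+n}$,
\begin{equation}\label{null}
\frac{\pa g^{\alpha\beta}}{\pa p_\gamma}(p)\,\Xi_\alpha\Xi_\beta\Xi_\gamma=0\qquad\text{whenever}\qquad g^{\alpha\beta}(p)\,\Xi_\alpha\Xi_\beta=0 .
\end{equation}
\end{definition}

For semilinear equations, null structure has been known to improve the local theory since the work of Klainerman and Machedon \cite{KM}. Tataru \cite{T} conjectured that \eqref{null} implies well-posedness of \eqref{eq} for some $s<s_n$; see also the discussions in \cite{AIT,ACYu}.

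Ai, Ifrim and Tataru \cite{AIT} proved this for the time-like minimal surface equation, with a gain of $\frac38$ derivatives for $n=2$ and $\frac14$ for $n\ge3$. Moschidis and Rodnianski \cite{MR} improved the gain for that equation when $n=3$. For the Einstein vacuum equations, Klainerman, Rodnianski and Szeftel \cite{KRS} used null structure to reach the endpoint of the generic range. To our knowledge, no result below $s_n$ was known under the assumption \eqref{null} alone. We prove one here.

\subsection{Motivation}
Our starting point is Zhang's work \cite{Z} on the two-dimensional compressible Euler equations, where the vorticity is slightly too rough for the argument of \cite{ST}. In \cite{Z} the data are truncated in frequency, and the lossless theory is applied on time intervals whose length is a small negative power of the truncation frequency. Summing over these intervals and comparing different truncations gives a Strichartz estimate with a small loss. The scheme goes back to \cite{AIT} and to Andersson--Zhang \cite{AZ}.

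In \cite{Z} the loss is paid for by the spare regularity of the velocity and the density. At $s=s_n-\epsilon$ there is no spare regularity, and the scheme yields only
\[
\|P_\nu\pa^2u\|_{L^2_tL^\infty_x}\lesssim\nu^{C\epsilon}.
\]
The usual energy estimates need $\pa^2u\in L^1_tL^\infty_x$. So we have to extract from \eqref{null} a fixed power of $\nu$, however small.

For minimal surfaces the quadratic interactions vanish to second order in the angle between two null directions. This matches the vanishing of the resonance function, and the energy corrections in \cite{AIT} exploit it. Condition \eqref{null} gives only first order vanishing, so the normal form in the sense of Shatah \cite{Sh} is singular. We therefore cut at an angle $\theta$ which is a small negative power of the frequency, as is customary for semilinear null forms. Nearly parallel interactions gain $\theta$. The others are integrated by parts in time, at a harmless cost $\theta^{-C}$.

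When the three frequencies are not too far apart, this can be done after freezing the coefficients, at the scale used in \cite{BC,T1}. The difficult case is the action of a frequency $\nu$ on a much higher frequency $\lambda$. The gain is then only a power of $\nu$, and integration by parts brings in all the frequencies of $\pa^2u$ between $\nu$ and $\lambda$.

The key observation is that these new terms again have null structure, and are tested against smaller symbols. Hence the best constant $\cM$ in a suitable family of estimates satisfies $\cM\le\eta(1+\cM)$ with $\eta$ small. This way of closing resembles the a priori estimates for rough transport equations in \cite{BG}. It avoids the construction of an exact corrected energy.

\subsection{Notations}
\begin{itemize}
\item Greek indices run from $0$ to $n$ and Latin indices from $1$ to $n$. We write $\pa=(\pa_t,\pa_x)$, $D=-i\pa_x$, $g^{\alpha\beta,\gamma}=\pa g^{\alpha\beta}/\pa p_\gamma$ and $\phi=(u,\pa u)$.
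\item $\|\cdot\|_q$ is the norm of $L^q(\R^n)$, and $\langle\cdot,\cdot\rangle$ is the inner product of $L^2(\R^n)$. Mixed norms are taken over $[0,T]\times\R^n$. The letter $J$ denotes a subinterval of $[0,T]$.
\item $S_\ell=\varphi(D/\ell)$, where $\varphi$ is smooth and radial, equals $1$ for $|\xi|\le1$, and vanishes for $|\xi|\ge2$. For dyadic $\lambda\ge2$ we set $P_\lambda=S_\lambda-S_{\lambda/2}$, and $P_1=S_1$. We write $f_\lambda=P_\lambda f$ and $\widetilde P_\lambda=S_{8\lambda}-S_{\lambda/16}$.
\item We fix $r_0=s_n-\frac{21}{20}$. For $2\le n\le5$,
\begin{equation}\label{r0}
r_0-\frac n2\ge\frac9{20},\qquad r_0-1-\frac35\cdot\frac n2\ge\frac1{20}.
\end{equation}
\item We use parameters $\sigma\ll\delta_1\ll\kappa\ll\delta_0\ll1$ depending only on $n$, and put $\epsilon=\sigma/200$.
\item A constant $C$ in an exponent depends only on $n$. Implicit constants may depend on $g$, $N$, the Sobolev exponents, and on $\cK$ and $R$ in \eqref{H} below. They never depend on $T$, on $\theta$, or on frequencies.
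\end{itemize}

\subsection{Statement of the result}
\begin{theorem}\label{main}
Let $2\le n\le5$. There is $\epsilon=\epsilon(n)>0$ such that the following holds for every equation \eqref{eq} satisfying \eqref{null}, and every $s\in(s_n-\epsilon,s_n]$.

Given a compact set $\cK_0\subset\cO$ and $M_0>0$, there is $T>0$ such that all data with
\[
\|u[0]\|_{\cH^s}\le M_0,\qquad \phi(0,\R^n)\subset\cK_0
\]
give rise to a solution $u$ with $u[\cdot]\in C([0,T];\cH^s)$. Moreover:
\begin{enumerate}
\item $\phi$ stays in a compact subset of $\cO$, and
\[
\sup_{t}\|u[t]\|_{\cH^s}\lesssim\|u[0]\|_{\cH^s},\qquad \|P_\nu\pa^2u\|_{L^2_tL^\infty_x}\lesssim\nu^{84\epsilon};
\]
\item if the data are in $H^\infty$, then $u$ is the classical solution, and it is smooth on $[0,T]$;
\item the map $u[0]\mapsto u[\cdot]$ is continuous from $\cH^s$ to $C([0,T];\cH^s)$, so $u$ is the unique limit of smooth solutions;
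\item for two data which are close in $\cH^s$,
\[
\sup_t\|u[t]-\tilde u[t]\|_{\cH^1}\lesssim\|u[0]-\tilde u[0]\|_{\cH^1}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The equation need not be variational and the data need not be small. For example, the theorem applies to
\[
(\Delta-\pa_t^2)u=\pa_1u\,\pa_2\pa_tu-\pa_2u\,\pa_1\pa_tu ,
\]
whose interactions vanish only to first order in the angle.
\item Potential flow of the Chaplygin gas is governed by the symbol $(1+2p_0+|p'|^2)|\xi|^2-(\tau+p'\cdot\xi)^2$, where $p'=(p_1,\dots,p_n)$. It satisfies \eqref{null}. Thus the velocity and density of such flows may be taken rougher than $H^{7/4}(\R^2)$ or $H^2(\R^3)$.
\item The number $\epsilon$ is small, and we do not try to find the best one. For minimal surfaces the results of \cite{AIT,MR} are much stronger.
\item The upper bound on $n$ comes from Theorem \ref{STthm} below. Uniqueness is asserted in the sense of (3) only.
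\end{enumerate}
\end{remark}

\subsection{Outline of the paper}
In Section \ref{s2} we collect the basic structures and state the energy estimates. In Section \ref{s3} we deduce Theorem \ref{main} from them. Section \ref{s4} reduces the energy estimates to two propositions at a fixed frequency, which are proved in Sections \ref{s5} and \ref{s6}.

\section{Structures and energy estimates}\label{s2}
\subsection{Good formulations}
For $p\in\cO$, the quadratic form $|\xi|_p^2=(g^{0j}\xi_j)^2+g^{jk}\xi_j\xi_k$ is positive definite. Put $\omega_\pm(p,\xi)=g^{0j}\xi_j\pm|\xi|_p$ and
\begin{gather*}
\Box_p=g^{\alpha\beta}(p)\pa_\alpha\pa_\beta=-(\pa_t-i\omega_+(p,D))(\pa_t-i\omega_-(p,D)),\\
\cQ_p(f_1,f_2)=g^{\alpha\beta,\gamma}(p)\,\pa_\alpha\pa_\beta f_1\,\pa_\gamma f_2 .
\end{gather*}
If $p$ is replaced by a function of $(t,x)$, the coefficients are evaluated pointwise and stand to the left of the derivatives. Since $g^{00}$ is constant, neither $\cQ_p$ nor $\Box_p-\Box_{p'}$ contains $\pa_t^2$.

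Fix $p$. If the spatial frequencies of $f$ stay away from zero, we define its half waves by
\[
f^\pm=\pm(2i|D|_p)^{-1}(\pa_t-i\omega_\mp(p,D))f .
\]
For each sign we write $\xi=\rho e$ with $\rho=\pm|\xi|_p$ and $|e|_p=1$. The covector $\Theta(e)=(\omega_+(p,e),e)$ is null, and
\begin{equation}\label{half}
\widehat{\pa_\alpha f}=\sum_\pm i\rho\,\Theta_\alpha(e)\widehat{f^\pm},\qquad
(\pa_t-i\omega_\pm(p,D))f^\pm=\mp(2i|D|_p)^{-1}\Box_pf .
\end{equation}
We will use the following standard fact. Suppose that a multiplier is supported where $|\rho|\sim\nu$ and $e$ lies in a cap of radius $\theta$, and that it is bounded together with its derivatives $(\nu\pa_\rho)^j(\theta\pa_e)^k$. Then its kernel is bounded in $L^1$, uniformly in $\nu$ and $\theta$.

The linearization of \eqref{eq} is
\begin{equation}\label{lin}
\Box_\phi v+\cQ_\phi(u,v)=\pa_{p_\gamma}N\,\pa_\gamma v+(\pa_{p_*}N-\pa_{p_*}g^{\alpha\beta}\pa_\alpha\pa_\beta u)\,v .
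\end{equation}

\subsection{Commutator estimates}
Define the control function
\[
\cB(t)=1+\sum_\nu\nu^{-\sigma}\|P_\nu\pa\phi(t)\|_\infty .
\]
Let $\cK\subset\cO$ be compact and $R>0$. We work with $H^\infty$ solutions on $[0,T]$, $T\le1$, such that
\begin{equation}\label{H}
\phi([0,T]\times\R^n)\subset\cK,\qquad \|\phi\|_{L^\infty_tH^{r_0}_x}\le R,\qquad\|\cB\|_{L^2_t}\le1 .
\end{equation}
The equation expresses $\pa_t^2u$ through $\phi$ and $\pa_x\phi$. Hence, by \eqref{r0},
\begin{equation}\label{basic}
\begin{gathered}
\|\pa\phi\|_{H^{r_0-1}}+\|\phi\|_{C^{9/20}}\lesssim1,\qquad \|\phi\|_{C^{1-\sigma}}\lesssim\cB,\\
\|\pa\phi_\nu\|_\infty\lesssim\min(\cB\nu^\sigma,\nu^{11/20}).
\end{gathered}
\end{equation}
In particular $S_\nu\phi$ takes values in a fixed compact subset of $\cO$ when $\nu$ is large.

We treat two cases together:
\begin{itemize}
\item[(N)] $v=u$, $r\in[r_0,4]$, and $F_0=N(\phi)$;
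\item[(L)] $v$ is an $H^\infty$ solution of \eqref{lin}, $r=0$, and $F_0$ is the right side of \eqref{lin}.
\end{itemize}
In both cases we put $X=\sup_t\|v[t]\|_{\cH^{r+1}}$. Then $\|F_0\|_{H^r}\lesssim X$. This follows from Moser's inequality in case (N), and from $H^1\cdot H^{r_0-1}\subset L^2$ in case (L).

\begin{lemma}\label{crude}
Assume \eqref{H}. Then
\[
\|\Box_\phi u_\nu\|_\infty\lesssim\cB^2\nu^{2\sigma-1},\qquad \|\Box_\phi v_\mu\|_2\lesssim\cB\mu^{2\sigma-r}X .
\]
For large $\nu$ we also have $\|\Box_{S_\nu\phi}S_\nu u\|_\infty\lesssim\cB$.
\end{lemma}
\begin{proof}
The commutators of $\Box_\phi$ with $S_\nu$ and $P_\nu$ have the form $[G,\cdot]\pa_jY$, where $G$ is a component of $g(\phi)-g(0)$ and $Y$ is a first derivative of the unknown. Splitting $Y$ into low, comparable and high frequencies gives the standard bounds
\begin{align*}
\|[G,S_\nu]\pa_jY\|_\infty&\lesssim\nu^{1-a-b}\|G\|_{C^a}\|Y\|_{C^b}\qquad(0<a,b<1<a+b),\\
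\|[G,P_\mu]\pa_jY\|_2&\lesssim\mu^{\sigma-r}\big(\|G\|_{C^{1-\sigma}}\|Y\|_{H^r}+\|Y\|_{C^{1-\sigma}}\|G\|_{H^r}\big)\qquad(r>\sigma).
\end{align*}
The first, with $a=b=1-\sigma$, and the bound $\|P_\nu N(\phi)\|_\infty\lesssim\cB\nu^{\sigma-1}$ prove the first claim. With $a=\frac9{20}$, $b=1-\sigma$ and $\|\phi-S_\nu\phi\|_\infty\lesssim\nu^{-9/20}$ we obtain the last claim. The second bound settles case (N).

In case (L), write
\[
[G,P_\mu]\pa_jY=[G,P_\mu\pa_j]Y+P_\mu(\pa_jG\,Y).
\]
By its kernel, the first term is $O(\cB\mu^\sigma X)$ in $L^2$. The second term and $P_\mu\cQ_\phi(u,v)$ have the form $P_\mu(\pa\phi\cdot Y')$ with $\|Y'\|_2\lesssim X$. The part $S_{\mu^2}\pa\phi$ contributes $\cB\mu^{2\sigma}X$. By Bernstein's inequality, the rest contributes $\mu^{n/2+2(1-r_0)}X\le X$.
\end{proof}

\subsection{Energy estimates}
The following is the main estimate of the paper.
\begin{proposition}\label{energy}
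Assume \eqref{null}. There is $T_0=T_0(\cK,R,r)>0$ such that, if \eqref{H} holds and $T\le T_0$, then in both cases (N) and (L)
\[
\sup_{0\le t\le T}\|v[t]\|_{\cH^{r+1}}\lesssim\|v[0]\|_{\cH^{r+1}} .
\]
\end{proposition}

\section{Proof of Theorem \ref{main}}\label{s3}
In this section we assume Proposition \ref{energy}. We use the classical theory \cite{HKM} freely. For $m>\frac n2+2$ it gives a lifespan depending only on the $\cH^m$ norm and on a compact set containing the values of $\phi$. It also gives persistence of higher regularity and smooth dependence of $H^\infty$ solutions on parameters.

\subsection{Strichartz estimates on short time intervals}
Put $r_1=s_n-1+\epsilon$. We need the theorem of Smith and Tataru for vector-valued unknowns, the form in which it applies to \eqref{eq}.

\begin{theorem}[\cite{ST}]\label{STthm}
Let $2\le n\le5$. Consider the system
\[
g^{\alpha\beta}(\Psi)\pa_\alpha\pa_\beta\Psi=q^{\alpha\beta}(\Psi)\pa_\alpha\Psi\,\pa_\beta\Psi,
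\]
where $g$ is Lorentzian, $g^{00}=-1$, and $g,g^{-1},q$ are smooth and bounded with all their derivatives. For each $M$ there are $T_1,M_1>0$ with the following property. Smooth data with $\|\Psi[0]\|_{\cH^{r_1}}\le M$ have a smooth solution on $[0,T_1]$, and all solutions of $g^{\alpha\beta}(\Psi)\pa_\alpha\pa_\beta\psi=0$ satisfy
\[
\|\pa\psi\|_{L^2([0,T_1];L^\infty)}\le M_1\|\psi[0]\|_{\cH^{r_1}} .
\]
\end{theorem}

Scaling and localization, as in \cite{ST,Z}, make the dependence on the data polynomial.

\begin{lemma}\label{poly}
Assume \eqref{H} and $\|\phi\|_{L^\infty_tH^{r_1}_x}\le A$ with $A\ge1$. Then $\|\pa\phi\|_{L^2_tL^\infty_x}\lesssim A^{14}$.
\end{lemma}
\begin{proof}
The equation gives $\|\pa_t\phi\|_{H^{r_1-1}}\lesssim A$. Differentiating \eqref{eq}, we find that $\Box_\phi\phi$ is a polynomial of degree two in $\pa\phi$, with coefficients smooth in $\phi$, which vanishes when $\phi$ and $\pa\phi$ vanish. Since $r_0>\frac n2$, it follows that
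\begin{equation}\label{src}
\|\Box_\phi\phi\|_{H^{r_1-1}}\lesssim(1+\|\pa\phi\|_\infty)A .
\end{equation}
Fix $t_0$ and adjoin the unknown $t-t_0$, whose time derivative is $1$. Then $\Psi=(\phi,t-t_0)$ solves a system as in Theorem \ref{STthm}, after the coefficients are extended from a neighbourhood of $\cK$.

Let $l=A^{-2}$ and $\widetilde\Psi(t,x)=\Psi(t_0+lt,lx)$. This function solves the same system. Since $r_1-\frac n2>\frac12$, the $\dot H^{r_1}\times\dot H^{r_1-1}$ norm of its data is $\lesssim l^{r_1-n/2}A\le1$. Also $\widetilde\Psi(0)$ is bounded and $0<r_1-1<\frac n2$. So after a smooth cutoff to any ball of fixed radius, these data are $O(1)$ in $\cH^{r_1}$.

Decompose the data of a linear wave by a partition of unity on unit balls. By finite speed of propagation, each piece sees only the metric of one of these localized solutions. Theorem \ref{STthm} applies to each piece. The supports have bounded overlap, so the estimates can be square summed. Undoing the scaling, we obtain for $\Box_\phi\psi=0$
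\[
\|\pa\psi\|_{L^2([t_0,t_0+lT_1]\cap[0,T];L^\infty)}\lesssim l^{-\frac{n+1}2}\|\psi[t_0]\|_{\cH^{r_1}} .
\]
By Duhamel's formula and \eqref{src}, on any interval $J$ of length at most $lT_1$,
\[
\|\pa\phi\|_{L^2_JL^\infty}\lesssim A^{n+2}\big(1+|J|^{1/2}\|\pa\phi\|_{L^2_JL^\infty}\big).
\]
The last term is absorbed if $|J|\le cA^{-2n-4}$ with $c$ small. Summing over $O(A^{2n+4})$ such intervals gives the bound $A^{2n+4}\le A^{14}$.
\end{proof}

\subsection{A bootstrap argument}
Let $u^\ell$ be the classical solution with data $S_\ell u[0]$, where $\ell\ge\ell_0$ is real. Choose $d>0$ so that the closed $2d$-neighbourhood $\cK$ of $\cK_0$ lies in $\cO$. Choose $\ell_0$ and $R$, depending on $\cK_0$ and $M_0$, so that the values of $\phi^\ell(0)$ are within distance $d$ of $\cK_0$ and $\|\phi^\ell(0)\|_{H^{s-1}}\le R/2$.

\begin{proposition}\label{boot}
There is $T=T(\cK_0,M_0,s)>0$ such that every $u^\ell$ exists on $[0,T]$ and satisfies \eqref{H} and
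\begin{equation}\label{loss}
\|P_\nu\pa\phi^\ell\|_{L^2_tL^\infty_x}\lesssim\nu^{84\epsilon}.
\end{equation}
\end{proposition}
\begin{proof}
Fix $\ell_1<\infty$. Suppose that all $u^\ell$ with $\ell_0\le\ell\le\ell_1$ exist and satisfy \eqref{H} on $[0,T]$, with $T$ small. By case (N) of Proposition \ref{energy},
\[
\|\phi^\ell\|_{L^\infty_tH^{s-1}_x}\lesssim1,\qquad\|\phi^\ell\|_{L^\infty_tH^{r_1}_x}\lesssim\ell^{2\epsilon}.
\]
So Lemma \ref{poly} gives $\|\pa\phi^\ell\|_{L^2_tL^\infty_x}\lesssim\ell^{28\epsilon}$. This proves \eqref{loss} for $\ell\le\ell'$, where $\ell'=\max(\nu^3,\ell_0)$.

For $\ell>\ell'$, we apply case (L) to $\pa_\ell u^\ell$ and integrate in $\ell$. This gives $\|\phi^\ell-\phi^{\ell'}\|_2\lesssim(\ell')^{1-s}$. The equation and the product laws $H^{r_0}\cdot H^{-1}\subset H^{-1}$ and $L^2\cdot H^{r_0-1}\subset H^{-1}$ give the same bound for $\pa(\phi^\ell-\phi^{\ell'})$ in $H^{-1}$. Hence
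\[
\|P_\nu\pa(\phi^\ell-\phi^{\ell'})\|_\infty\lesssim\nu^{\frac n2+1+3(1-s)}\le1,
\]
and \eqref{loss} follows for all $\ell\le\ell_1$.

We now improve \eqref{H}. Since $84\epsilon<\sigma/2$, \eqref{loss} and \eqref{basic} yield
\[
\|\cB\|_{L^2_t}\lesssim T^{1/2}+\sum_\nu\nu^{-\sigma}\min(\nu^{\sigma/2},T^{1/2}\nu),
\]
which tends to zero with $T$. Since $\pa_t\phi^\ell$ is bounded in $H^{s-2}$, interpolation gives
\[
\|\phi^\ell(t)-\phi^\ell(0)\|_{H^{r_0}}\lesssim t^{s-1-r_0}.
\]
So for small $T$, independent of $\ell_1$, all three conditions in \eqref{H} hold with room to spare.

Finally, case (N) with $r=s$ bounds the family in $\cH^{s+1}$, and $s+1>\frac n2+2$. The classical theory therefore continues all its members for a common time, and \eqref{H} persists for a short while. A continuity argument in $T$ completes the proof, since $\ell_1$ is arbitrary.
\end{proof}

\subsection{Passage to rough data}
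\begin{proof}[Proof of Theorem \ref{main}]
We apply Proposition \ref{boot} after enlarging $\cK_0$ and $M_0$ slightly, so that it covers all data near the given ones. The rest is the usual frequency envelope argument; see \cite{IT}. For dyadic $\ell$ let
\[
c_\ell=\sum_\mu\min(\mu/\ell,\ell/\mu)^{1/2}\|P_\mu u[0]\|_{\cH^s}.
\]
Proposition \ref{energy} gives, uniformly in $t$,
\[
\|u^\ell[t]\|_{\cH^{s+1}}\lesssim\ell c_\ell,\qquad\|(u^{2\ell}-u^\ell)[t]\|_{\cH^1}\lesssim\ell^{1-s}c_\ell .
\]
Thus $\|P_\mu(u^{2\ell}-u^\ell)[t]\|_{\cH^s}\lesssim\min((\mu/\ell)^{s-1},\ell/\mu)\,c_\ell$. By Schur's test, $u^\ell$ converges in $C([0,T];\cH^s)$ to a solution $u$, and
\begin{equation}\label{tail}
\sup_t\|(u-u^\ell)[t]\|^2_{\cH^s}\lesssim\sum_{\mu\ge\ell}c_\mu^2 .
\end{equation}
The bounds in (1) pass to the limit. For $H^\infty$ data the family is bounded in $\cH^{s+1}$, which gives (2). To prove (4), join the two data by a segment, regularize, and apply case (L) to the derivative along the segment.

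If $u_k[0]\to u[0]$ in $\cH^s$, the right sides of \eqref{tail} tend to zero as $\ell\to\infty$, uniformly in $k$. For fixed $\ell$ we have $u_k^\ell\to u^\ell$ in $C([0,T];\cH^s)$, by (4) and the $\cH^{s+1}$ bound. This proves (3).
\end{proof}

\section{The proof of Proposition \ref{energy}: reduction to a fixed frequency}\label{s4}
From now on we assume \eqref{null} and \eqref{H}. Let $\lambda$ be a large dyadic number, and let $\Lambda$ be the largest dyadic number not exceeding $\lambda^{1-\kappa}$. Put
\begin{gather*}
U=S_\Lambda u,\qquad\Phi=S_\Lambda\phi,\qquad\cL=\Box_\Phi+\cQ_\Phi(U,\cdot),\\
V=\widetilde P_\lambda v,\qquad F=\cL V .
\end{gather*}
We measure $F$ by testing it against approximate half waves. For $w$ with spatial Fourier support in $\mathcal A=\{\lambda/4\le|\xi|\le4\lambda\}$, let
\[
\|w\|_W=\|w\|_{L^\infty_tL^2_x}+\lambda^{-1/2}\|(\pa_t-i\omega_+(\Phi,D))w\|_{L^2_tL^2_x},
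\]
and define
\[
\cF_\lambda=\lambda^{-1/2}\|F\|_{L^2_tL^2_x}+\sup_{J,\ \|w\|_W\le1}\Big|\int_J\langle F,w\rangle\,dt\Big| .
\]

\begin{proposition}\label{high}
For large $\lambda$, we have $\cF_\lambda\lesssim\lambda^{-r-\kappa}X+\|\widetilde P_\lambda F_0\|_{L^1_tL^2_x}$.
\end{proposition}

\begin{proposition}\label{low}
For every $\eta\in(0,1)$ there are $\lambda_0$ and $T_0$ such that, for $\lambda\ge\lambda_0$ and $T\le T_0$,
\[
\|\pa v_\lambda\|_{L^\infty_tL^2_x}\lesssim\|\pa V(0)\|_2+\eta\|\pa V\|_{L^\infty_tL^2_x}+\eta^{-1}\cF_\lambda .
\]
The implicit constant does not depend on $\eta$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{energy} from Propositions \ref{high} and \ref{low}]
Let
\[
Z^2=\sum_\lambda\sup_t\|v_\lambda[t]\|^2_{\cH^{r+1}}.
\]
Then $X\lesssim Z<\infty$. For $\lambda<\lambda_0$, Lemma \ref{crude} and $\int_0^T\cB\,dt\le T^{1/2}$ give
\[
\|v_\lambda[t]-v_\lambda[0]\|_{\cH^{r+1}}\le C(\lambda_0)T^{1/2}X .
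\]
For $\lambda\ge\lambda_0$ we multiply the two propositions by $\lambda^r$ and take the square sum. Using $\|F_0\|_{L^1_tH^r_x}\lesssim TX$, we obtain
\[
Z\lesssim\|v[0]\|_{\cH^{r+1}}+\big(\eta+\eta^{-1}(\lambda_0^{-\kappa}+T)+C(\lambda_0)T^{1/2}\big)Z .
\]
We choose $\eta$ small, then increase $\lambda_0$, then decrease $T$, and absorb the last term.
\end{proof}

\section{The proof of Proposition \ref{high}}\label{s5}
For a triple of dyadic frequencies, $\lambda_-$ denotes the smallest and $\lambda_+$ the largest.

\subsection{A trilinear estimate with constant coefficients}
\begin{lemma}\label{cc}
Let $p$ lie in a compact subset of $\cO$ and let $0<\theta<1$. Let $f_1,f_2,w$ have spatial frequencies of size $\lambda_1,\lambda_2,\lambda_3$. For $\{q_1,q_2\}=\{2,\infty\}$ put
\begin{gather*}
A_i=\|\pa f_i\|_{q_i},\qquad E_i=\|\Box_pf_i\|_{q_i}\qquad(i=1,2),\\
A_3=\|w\|_2,\qquad E_3=\|(\pa_t-i\omega_+(p,D))w\|_2 .
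\end{gather*}
Then
\begin{multline*}
\Big|\int_J\langle\cQ_p(f_1,f_2),w\rangle dt\Big|\lesssim\lambda_1\theta\int_JA_1A_2A_3\,dt\\
+\frac{\lambda_1\theta^{-C}}{\lambda_-}\Big(\sum_{t\in\pa J}A_1A_2A_3+\int_J(E_1A_2A_3+A_1E_2A_3+A_1A_2E_3)\,dt\Big).
\end{multline*}
\end{lemma}
\begin{proof}
Decompose $f_1$ and $f_2$ into half waves by \eqref{half}, and fix the two signs. Write the frequencies as $\xi_i=\rho_ie_i$, with $\rho_3>0$. Only $\xi_1+\xi_2=\xi_3$ contributes, so we may assume that the two largest frequencies are comparable. Up to a constant, the symbol of the form is
\[
m=\rho_1^2\rho_2\,g^{\alpha\beta,\gamma}(p)\,\Theta_\alpha(e_1)\Theta_\beta(e_1)\Theta_\gamma(e_2).
\]
The resonance function is $\Omega=\rho_1+\rho_2-\rho_3$. Expanding $|\xi_1+\xi_2|_p^2$ and $|\xi_3-\xi_2|_p^2$ gives
\[
\Omega\,(\rho_1+\rho_2+\rho_3)=\rho_1\rho_2|e_1-e_2|_p^2,\qquad\Omega\,(\rho_1-\rho_2+\rho_3)=\rho_2\rho_3|e_2-e_3|_p^2 .
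\]
Since $|\rho_i\rho_j|\gtrsim\lambda_-\lambda_+$ for $i\ne j$, it follows that
\begin{equation}\label{res}
|\Omega|\gtrsim\lambda_-\max_{i,j}|e_i-e_j|_p^2 .
\end{equation}
Decompose the three functions by a smooth partition of unity in $e_i$ into caps of radius $\theta$.

\emph{Three caps within distance $\theta$ of each other.} Expand $\Theta(e_1)$ and $\Theta(e_2)$ about $\Theta(e_*)$, where $e_*$ is a point of the first cap. The leading term of $m$ vanishes by \eqref{null}. Each other term is a product of a multiplier in $\xi_1$ and a multiplier in $\xi_2$, one of which carries a factor $O(\theta)$. Cap multipliers are uniformly bounded on $L^\infty$. Each cap belongs to $O(1)$ such triples, so the two $L^2$ factors can be summed by the Cauchy--Schwarz inequality. The total is $O(\lambda_1\theta A_1A_2A_3)$ at each time.

\emph{All other triples.} There are $O(\theta^{-C})$ of them, and $|\Omega|\gtrsim\lambda_-\theta^2$ on each, by \eqref{res}. Take as coordinates the frequency $\xi'$ of size $\lambda_-$ and one other frequency $\xi''$. Then
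\[
\Omega=\pm|\xi'|_p\pm|\xi''|_p\pm|\xi''\pm\xi'|_p .
\]
Its derivatives with respect to $\xi'/\lambda_-$ and $\xi''/\lambda_+$ are $O(\lambda_-+|\Omega|)$, whether or not the two large terms cancel. So $m/\Omega$, multiplied by the cutoffs, has a kernel with $L^1$ norm $O(\lambda_1^2\lambda_2\theta^{-C}/\lambda_-)$. It defines a trilinear form with this bound on $L^\infty\times L^2\times L^2$, in any order.

The time derivative of this form is a constant multiple of the original one, plus three terms in which one factor is replaced by $(\pa_t-i\omega_\pm)f_i^\pm$ or $(\pa_t-i\omega_+)w$. We integrate over $J$ and use \eqref{half}.
\end{proof}

\subsection{Freezing the coefficients}
\begin{lemma}\label{frozen}
Let $\|w\|_W\le1$, and suppose that the triple $(\nu,\mu,\lambda)$ satisfies $\lambda_-\ge\lambda_+^{3/5}$. Then
\[
\Big|\int_J\langle\cQ_\Phi(u_\nu,v_\mu),w\rangle dt\Big|+\frac\nu\mu\Big|\int_J\langle\cQ_\Phi(v_\mu,u_\nu),w\rangle dt\Big|\lesssim\lambda_+^{-\delta_0}\mu^{-r}X .
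\]
\end{lemma}
\begin{proof}
Normalize $\mu^{-r}X=1$. Let $h=\lambda_+^{-1/2}$, so that $h^{-1}\ll\min(\lambda_-,\Lambda)$. Let $\chi$ be a real Schwartz function with Fourier support in the unit ball and $\int\chi^3=1$, and put $\chi_y(x)=\chi((x-y)/h)$. Let $\zeta_j$ be a smooth partition of unity on $[0,T]$ at scale $h$. Choose $t_j\in[0,T]$ in the support of $\zeta_j$, and set $p=S_{1/h}\phi(t_j,y)$.

Let $\cB_*$ be the maximal function of $\cB\mathbf 1_{[0,T]}$, so that $\|\cB_*\|_{L^2}\lesssim1$. We have $\|\pa_tS_{1/h}\phi\|_\infty\lesssim\cB h^{-\sigma}$. Together with \eqref{basic}, this gives on the support of $\zeta_j$
\begin{equation}\label{osc}
|\phi(t,x)-p|+|\Phi(t,x)-p|\lesssim\cB_*(t)\,h^{1-\sigma}\big(1+|x-y|/h\big).
\end{equation}
We replace the first integral by
\[
\sum_j\int_{\R^n}\int_J\big\langle\cQ_p(\chi_yu_\nu,\chi_yv_\mu),\zeta_j\chi_yw\big\rangle\,dt\,\frac{dy}{h^n}.
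\]
The errors come from \eqref{osc} and from derivatives falling on $\chi_y$. They are
\[
\lesssim\nu^\sigma\big(h^{1-\sigma}+(h\lambda_-)^{-1}\big)\lesssim\lambda_+^{\sigma-1/10}.
\]

Apply Lemma \ref{cc}, with $\chi_yu_\nu$ in $L^\infty$. We estimate this factor uniformly in $y$, and the other two in $L^2(h^{-n}dy)$. By \eqref{osc} and Lemma \ref{crude}, the quantities $A_i$ and $E_i$ are bounded as follows:
\[
\begin{array}{lll}
\chi_yu_\nu:&A\lesssim\min(\cB\nu^{\sigma-1},\nu^{-9/20}),&E\lesssim\cB_*^2\,\lambda_+^{1/2+\sigma}\nu^{\sigma-1},\\[2pt]
\chi_yv_\mu:&A\lesssim1,&E\lesssim\cB_*\,\lambda_+^{1/2+\sigma},\\[2pt]
\zeta_j\chi_yw:&A\lesssim1,&E\lesssim\cB_*\,\lambda_+^{1/2+\sigma}+\|(\pa_t-i\omega_+(\Phi,D))w\|_2 .
\end{array}
\]
Indeed, changing the coefficients to their values at $p$ costs $\cB_*\lambda_+h^{1-\sigma}$, and commuting with $\chi_y$ or $\zeta_j$ costs $h^{-1}$. For the operator $\omega_+$, both statements follow from the rapid decay of its kernel at scale $\lambda^{-1}$.

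Each endpoint of $J$ meets $O(1)$ of the supports of the $\zeta_j$. Since $\lambda_-\ge\lambda_+^{3/5}$, the total is
\[
\lesssim\theta\lambda_+^\sigma+\theta^{-C}\big(\lambda_+^{11/20-3/5}+\lambda_+^{1/2+2\sigma-3/5}\big).
\]
We take $\theta=\lambda_+^{-2\delta_0}$, with $\delta_0$ small in terms of $C$. The second integral is treated in the same way, except that the factor $\lambda_1$ in Lemma \ref{cc} is now $\mu$ instead of $\nu$.
\end{proof}

\subsection{Proof of Proposition \ref{high}}
Write $F=\Box_\phi V+(\Box_\Phi-\Box_\phi)V+\cQ_\Phi(U,V)$. Lemma \ref{crude} and \eqref{basic} give $\|F\|_2\lesssim\cB\lambda^{\kappa+2\sigma-r}X$. This controls the first part of $\cF_\lambda$.

Now let $\|w\|_W\le1$. For a smooth function $G$ and every $k$, we have $\|P_MG(\Phi)\|_\infty\lesssim_k(\Lambda/M)^k$ when $M\ge\Lambda$. So a term contributes $O(M^{-100}X)$ if the Fourier supports force a coefficient $G(\Phi)$ to have frequency $M\gtrsim\lambda$. We call such terms negligible. In particular we may replace $F$ by $\cL u^\sharp$ in case (N), and by $\cL v$ in case (L), where $u^\sharp=u-U$. In the dyadic sums below we may also assume that the two largest frequencies are comparable.

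Define $G_2$ by
\[
g^{\alpha\beta}(\phi)=g^{\alpha\beta}(\Phi)+g^{\alpha\beta,\gamma}(\Phi)\pa_\gamma u^\sharp+G_2^{\alpha\beta}.
\]
Then $G_2^{00}=0$ and $|G_2|\lesssim|u^\sharp|+|\phi-\Phi|^2$. Therefore
\begin{equation}\label{G2}
\|G_2\|_\infty\lesssim\cB^2\Lambda^{2\sigma-2},\qquad\|G_2\|_{H^{r_0}}\lesssim1 .
\end{equation}

\textbf{Case (N).} The equation reads
\[
\cL u^\sharp=F_0-\Box_\Phi U-G_2^{\alpha\beta}\pa_\alpha\pa_\beta u-\cQ_\Phi(u^\sharp,u^\sharp).
\]
The term $\Box_\Phi U$ is negligible. We have $\|G_2\|_2\lesssim\cB\Lambda^{\sigma-1-r}X$ and $\|\pa_x\pa u^\sharp\|_2\lesssim\Lambda^{1-r}X$. Splitting $u=U+u^\sharp$ and using \eqref{G2}, we get
\[
\|G_2^{\alpha\beta}\pa_\alpha\pa_\beta u\|_2\lesssim\cB^2\Lambda^{2\sigma-1-r}X\lesssim\cB^2\lambda^{-r-1/2}X .
\]
The last term of the equation is a sum of $\cQ_\Phi(u_\nu,u_\mu)$ and $\cQ_\Phi(u_\mu,u_\nu)$ over $\Lambda<\nu\le\mu$. Here we may assume $\mu\gtrsim\lambda$ and $\mu/\nu\lesssim\lambda^\kappa$.

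If $\lambda_-\ge\lambda_+^{3/5}$, Lemma \ref{frozen} gives the bound $\lambda_+^{-\delta_0}\lambda^{\kappa-r}X$. Otherwise $\nu\sim\mu>\lambda^{5/3}$, and H\"older's inequality gives $\mu^{\sigma-r}X$. The sum is $O(\lambda^{-r-\kappa}X)$, because $\kappa\ll\delta_0$ and $r>1$.

\textbf{Case (L).} Now
\begin{multline*}
\cL v=F_0-G_2^{\alpha\beta}\pa_\alpha\pa_\beta v-(\cQ_\phi-\cQ_\Phi)(u,v)
-\cQ_\Phi(u^\sharp,v)-\cQ_\Phi(v,u^\sharp).
\end{multline*}
Let $\lambda'=\lambda^{5/3}$. By \eqref{r0}, we have $(\lambda')^{1-r_0}\lambda^{n/2}\le(\lambda')^{-1/20}$.

In the $G_2$ term, the part $S_{\lambda'}v$ contributes $\Lambda^{2\sigma-2}\lambda'X\lesssim\lambda^{-1/4}X$. A piece $v_\mu$ with $\mu\gtrsim\lambda'$ meets only the frequencies $\sim\mu$ of $G_2$. By \eqref{G2} and $\|w\|_\infty\lesssim\lambda^{n/2}$, it contributes $\mu^{1-r_0}\lambda^{n/2}X$. These bounds sum to $O((\lambda')^{-1/20}X)$.

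In $(\cQ_\phi-\cQ_\Phi)(u,v)$, the part $S_{\lambda'}u$ contributes $\Lambda^{-9/20}(\lambda')^\sigma X$. The rest contributes $(\lambda')^{1-r_0}\lambda^{n/2}X$.

There remain $\cQ_\Phi(u_\nu,v_\mu)$ and $\cQ_\Phi(v_\mu,u_\nu)$ with $\nu>\Lambda$, where we may assume $\mu/\nu\lesssim\lambda^\kappa$. If $\lambda_-\ge\lambda_+^{3/5}$, Lemma \ref{frozen} gives the bound $\lambda_+^{-\delta_0}\lambda^\kappa X$. Otherwise the smallest frequency is $\mu$ or $\lambda$, and $\nu\sim\lambda_+$. We put the factor of smallest frequency in $L^\infty$ by Bernstein's inequality. By \eqref{r0} this gives
\[
\lambda_+^{1-r_0}\lambda_-^{n/2}X\le\lambda_+^{-1/20}X .
\]
The sum is again $O(\lambda^{-\kappa}X)$.

In both cases $F_0$ contributes at most $\|\widetilde P_\lambda F_0\|_{L^1_tL^2_x}$. This proves Proposition \ref{high}. \qed

\section{The proof of Proposition \ref{low}}\label{s6}
Throughout this section,
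\begin{gather*}
Y=\|\pa V\|_{L^\infty_tL^2_x}+\cF_\lambda,\qquad \omega=\omega_+(\Phi,\xi),\qquad\tilde\omega=\omega_-(\Phi,\xi),\\
L=\pa_t-\pa_\xi\omega\cdot\pa_x .
\end{gather*}
Thus $L$ differentiates along the rays at fixed $\xi$.

\subsection{Symbols}
We write $\Op(a)=a(t,x,D)$, with the $x$ dependence on the left. All symbols are cut off to $|\xi|\sim\lambda$, by a cutoff equal to $1$ near the Fourier support of $V$. Fix a large integer $K=K(n)$. At each time let
\[
|a|_k=\max_{|\mathsf b|\le k}\sup_{x,\xi}\lambda^{|\mathsf b|}|\pa_\xi^{\mathsf b}a|,\qquad[a]_k=\max_{|\mathsf a|\le K}\Lambda^{-|\mathsf a|}|\pa_x^{\mathsf a}a|_k,\qquad[a]=[a]_K .
\]
Schur's test gives $\|\Op(a)\|_{L^2\to L^2}\lesssim|a|_{K-1}$. Taylor's formula, applied to the kernels, gives
\begin{equation}\label{calc}
\begin{aligned}
\Op(a)\Op(b)&=\Op(ab-i\pa_\xi a\cdot\pa_xb)+O(\lambda^{-2}|a|_K|\pa_x^2b|_K),\\
\Op(a)^*&=\Op(\bar a-i\pa_x\cdot\pa_\xi\bar a)+O(\lambda^{-2}|\pa_x^2a|_K).
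\end{aligned}
\end{equation}
If only the leading terms are kept, the errors are $O(\lambda^{-1}|a|_K|\pa_xb|_K)$ and $O(\lambda^{-1}|\pa_xa|_K)$. The Calder\'on--Vaillancourt theorem \cite{CV}, after a dilation by $(\Lambda\lambda)^{1/2}$, gives
\begin{equation}\label{CV}
\|\Op(a)\|_{L^2\to L^2}\lesssim\sup|a|+\lambda^{-\kappa/2}[a].
\end{equation}
We will use that $\|\pa_x^k\pa\Phi\|_\infty\lesssim\Lambda^k\min(\cB\Lambda^\sigma,\Lambda^{11/20})$ and $\Lambda^{1+\sigma}\le\lambda$.

A \emph{test symbol} is a smooth function $a(t,x,\xi)$ supported in $\xi\in\mathcal A$, for which the following norms are finite:
\[
\|a\|_{(0)}=\sup_t[a],\qquad\|a\|_{(1)}=\sup_t[a]_{K+1}+\big\|[\pa_{t,x}a]_{K+1}\big\|_{L^2_t}.
\]
A \emph{null symbol} is a function $c=\mathbf c^{\alpha\beta}(\Phi,\xi/\lambda)\,\pa_\alpha\pa_\beta U$, where $\mathbf c$ is smooth, $\mathbf c^{00}=0$, and
\[
\mathbf c^{\alpha\beta}(p,\xi)\,\Xi_\alpha\Xi_\beta=0\qquad\text{for}\qquad\Xi=(\omega_+(p,\xi),\xi).
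\]

\subsection{A transport equation for the energy}
\begin{lemma}\label{transport}
There are a function $z$ and null symbols $c_0,\dots,c_n$, whose coefficients $\mathbf c$ depend only on $g$, with the following properties. First,
\begin{equation}\label{equiv}
\|z\|_2\lesssim\|\pa V\|_2,\qquad\|\pa v_\lambda\|_2\lesssim\|P_\lambda z\|_2+\lambda^{-9/20}\|\pa V\|_2 .
\end{equation}
Second, let $\cE(a)=\langle\Op(a)z,z\rangle$. For every test symbol $a$ and every $J=[t_0,t_1]$,
\begin{multline}\label{evol}
\Big|\cE(a)\big|_{t_0}^{t_1}-\int_J\cE\Big(La+c_0a+\sum_jc_j\,\lambda\pa_{\xi_j}a\Big)dt\Big|\\
\lesssim\|a\|_{(0)}(T^{1/2}Y+\cF_\lambda)Y+\lambda^{-\kappa}\|a\|_{(1)}Y^2 .
\end{multline}
\end{lemma}
\begin{proof}
\textbf{Step 1: factorization.} Let $k^\gamma=g^{\alpha\beta,\gamma}(\Phi)\pa_\alpha\pa_\beta U$ and $\Xi=(\omega,\xi)$. We have
\[
L\tilde\omega=\pa_{p_\gamma}\omega_-\,L\pa_\gamma U+\pa_{p_*}\omega_-\,LU .
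\]
Let $\Gamma$ be the first term on the right, with $\pa_t^2U$ replaced by $\pa_t^2U+\Box_\Phi U$. Then $\Gamma$ is linear in $\pa_x\Phi$. By Lemma \ref{crude}, $|\Gamma-L\tilde\omega|_K\lesssim\lambda\cB$. Define the real symbols
\[
q=\frac{k^\gamma\Xi_\gamma-\Gamma}{\omega-\tilde\omega},\qquad\tilde q=k^0-q,
\]
and put
\[
z=\pa_tV-i\Op(\tilde\omega)V-\Op(\tilde q)V .
\]
These symbols solve $q+\tilde q=k^0$ and $\omega\tilde q+\tilde\omega q-\Gamma=-k^j\xi_j$. By \eqref{calc},
\begin{multline*}
(\pa_t-i\Op(\omega)-\Op(q))z=\pa_t^2V-\Op(i\omega+i\tilde\omega+q+\tilde q)\pa_tV\\
+\Op(-\omega\tilde\omega-iL\tilde\omega+i\omega\tilde q+i\tilde\omega q)V+E',
\end{multline*}
where $E'$ involves only $\pa_x\pa\Phi$ and products of two factors $\pa\Phi$. Thus $\|E'\|_2\lesssim\cB\Lambda^{1+\sigma}\|V\|_2$. It follows that
\begin{equation}\label{zeq}
\pa_tz=i\Op(\omega)z+\Op(q)z-F+E,\qquad\|E\|_2\lesssim\cB\|\pa V\|_2 .
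\end{equation}

Since $V$ is real and $\omega_-(p,-\xi)=-\omega_+(p,\xi)$, we have
\[
\operatorname{Im}z=\Op(|\xi|_\Phi)V+O_{L^2}(\Lambda^{11/20}\|V\|_2).
\]
The symbol $|\xi|_\Phi$ is elliptic and $P_\lambda$ commutes with complex conjugation. So the first order calculus bounds $\pa_xv_\lambda$, and then $\pa_tv_\lambda$, as claimed in \eqref{equiv}.

\textbf{Step 2: the identity.} By \eqref{zeq} and \eqref{calc},
\[
\frac d{dt}\cE(a)=\cE\big(La+\pa_x\omega\cdot\pa_\xi a+(2q-\pa_x\cdot\pa_\xi\omega)a\big)-\langle\Op(a)F,z\rangle-\langle\Op(a)z,F\rangle,
\]
up to an error $O((\cB[a]+\lambda^{-\kappa}[\pa_xa])Y^2)$. The time integral of this error is acceptable.

The function $w=\Op(a)^*z$ has Fourier support in $\mathcal A$. By \eqref{zeq} and the first order calculus,
\[
\|w\|_W\lesssim(\|a\|_{(0)}+\lambda^{-1/2}\|a\|_{(1)})Y .
\]
So the definition of $\cF_\lambda$ bounds the first term containing $F$. In the second, replace $\Op(a)$ by $\Op(\bar a)^*$ and argue in the same way. The replacement costs
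\[
\lambda^{-1}\|a\|_{(1)}\,Y\,\|F\|_{L^2_tL^2_x}\le\lambda^{-1/2}\|a\|_{(1)}Y^2 .
\]

\textbf{Step 3: null structure.} The terms in $\pa_x\omega$ and $\pa_x\cdot\pa_\xi\omega$ that come from the dependence on $p_*$ contain only $\pa_xU$. They can be put into the error. We are left with
\[
c_j=\lambda^{-1}\pa_{p_\gamma}\omega_+\,\pa_j\pa_\gamma U,\qquad c_0=2q-\pa_{\xi_j}\pa_{p_\gamma}\omega_+\,\pa_j\pa_\gamma U .
\]
Differentiating the relation $g^{\alpha\beta}\Xi_\alpha\Xi_\beta=0$ in $p_\gamma$ gives
\[
(\omega_+-\omega_-)\,\pa_{p_\gamma}\omega_+=g^{\alpha\beta,\gamma}\Xi_\alpha\Xi_\beta .
\]
Hence $\Xi_\gamma\pa_{p_\gamma}\omega_+=0$ by \eqref{null}. This shows that $c_1,\dots,c_n$ are null. By Euler's identity, so is the second term of $c_0$.

Finally, replace $\pa_\alpha\pa_\beta U$ by $\Xi_\alpha\Xi_\beta$ in $q$. Then $k^\gamma\Xi_\gamma$ vanishes by \eqref{null}. Also $\Gamma$ vanishes, because $\omega-\xi\cdot\pa_\xi\omega=0$ and $g^{\alpha\beta}\Xi_\alpha\Xi_\beta=0$. So $q$ is null.
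\end{proof}

\subsection{Integration along the rays}
A null symbol decomposes as $c=\sum_{\nu\le\Lambda}c^\nu$, where $c^\nu=\mathbf c^{\alpha\beta}(\Phi,\xi/\lambda)\pa_\alpha\pa_\beta u_\nu$.

\begin{lemma}\label{corr}
Let $\nu\le\Lambda$ be large and $0<\theta<1$. Then $c^\nu=Lb+\mathfrak r$ for $\xi\in\mathcal A$, where
\begin{gather*}
[b]_{K+2}\lesssim\theta^{-C}\nu^{-9/20},\qquad[\pa_{t,x}b]_{K+2}+[\mathfrak r]\lesssim\theta^{-C}\cB\nu^\sigma,\\
\sup|\mathfrak r|\lesssim\theta\cB\nu^\sigma+\theta^{-C}\cB^2\nu^{\sigma-9/20}.
\end{gather*}
\end{lemma}
\begin{proof}
First fix $p$ and $\xi$. Put $e_0=\xi/|\xi|_p$ and $L_p=\pa_t-\pa_\xi\omega_+(p,\xi)\cdot\pa_x$. Decompose $u_\nu$ by \eqref{half}, and write its frequency as $\rho e$.

On $u_\nu^\pm$, the operator $\mathbf c^{\alpha\beta}(p,\xi/\lambda)\pa_\alpha\pa_\beta$ acts by the multiplier
\[
m=-\rho^2\,\mathbf c^{\alpha\beta}(p,\xi/\lambda)\,\Theta_\alpha(e)\Theta_\beta(e),
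\]
which vanishes at $e=e_0$. The operator $L_p$ acts by the multiplier $\frac i2\rho|e-e_0|_p^2$, up to the term $\mp(2i|D|_p)^{-1}\Box_pu_\nu$.

Let $\chi_\theta(e)$ be a smooth cutoff at scale $\theta$, equal to $1$ for $|e-e_0|_p\le\theta$. Define $b_p$ by applying
\[
\frac{(1-\chi_\theta)\,m}{\frac i2\rho|e-e_0|_p^2}
\]
to $u_\nu^\pm$ and summing over the two signs. Then
\[
b_p(t,x,\xi)=\int\mathsf K^\gamma(p,\xi/\lambda,y)\,\pa_\gamma u_\nu(t,x-y)\,dy .
\]
The kernel $\mathsf K$ and the finitely many derivatives in $(p,\xi/\lambda)$ that we need are $O(\theta^{-C}\nu^n(1+\nu|y|)^{-n-2})$.

The cap multiplier $\chi_\theta m$ has a kernel with $L^1$ norm $O(\theta\nu^2)$. Therefore
\begin{multline}\label{bp}
|\mathbf c^{\alpha\beta}\pa_\alpha\pa_\beta u_\nu-L_pb_p|(x)\\
\lesssim\theta\cB\nu^\sigma+\theta^{-C}\int\frac{\nu^n}{(1+\nu|y|)^{n+2}}|\Box_pu_\nu(x-y)|\,dy .
\end{multline}

Now let $b$ be $b_p$ evaluated at $p=S_\nu\phi(t,x)$. The bounds on $b$ and $\pa_{t,x}b$ follow from \eqref{basic} and $\nu\le\Lambda$. They imply the bound on $[\mathfrak r]$.

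For this value of $p$, Lemma \ref{crude} and \eqref{basic} give
\[
|\Box_pu_\nu(x-y)|\lesssim\cB^2\nu^{2\sigma-1}(1+\nu|y|).
\]
So the right side of \eqref{bp} is acceptable. Three other errors contribute to $\mathfrak r$: replacing $\Phi$ by $p$ in $\mathbf c$, replacing $\Phi$ by $p$ in $L$, and differentiating $p$. Since $|\Phi-p|\lesssim\nu^{-9/20}$ and $|\pa p|\lesssim\cB\nu^\sigma$, each is $O(\theta^{-C}\cB\nu^{\sigma-9/20})$.
\end{proof}

\subsection{The absorption argument}
We may assume $Y>0$. Let $\cM$ be the smallest constant such that
\begin{equation}\label{M}
\Big|\int_J\cE(ca)\,dt\Big|\le\cM\,\|a\|_{(0)}^{1/2}\|a\|_{(1)}^{1/2}\,Y^2
\end{equation}
for all $c\in\{c_0,\dots,c_n\}$, all intervals $J$ and all test symbols $a$. Schur's test gives
\begin{equation}\label{triv}
\int_0^T|\cE(c^\nu a)|\,dt\lesssim T^{1/2}\nu^\sigma\|a\|_{(0)}Y^2 .
\end{equation}
In particular $\cM\lesssim\Lambda^\sigma$ is finite.

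\begin{lemma}\label{absorb}
For every $\eta>0$ we have $\cM\le\eta$, provided that $\lambda$ is large and $T$ is small. The thresholds for $\lambda$ and $T$ are independent of each other.
\end{lemma}
\begin{proof}
Normalize $Y=1$ and $\|a\|_{(0)}=1$, and put $A=\|a\|_{(1)}\ge1$. Let $\nu_0$ be a large constant and $\nu_1=\nu_0A^{2/\delta_1}$. Since $\sigma\le\delta_1/4$, \eqref{triv} shows that the frequencies $\nu\le\nu_1$ contribute $O(T^{1/2}\nu_0A^{1/2})$.

Let $\nu_1<\nu\le\Lambda$ and $\theta=\nu^{-\delta_1}$. Cut $a$ off from a $\theta\lambda$-neighbourhood of $\pa\mathcal A$, and mollify in $\xi$ at a smaller comparable scale. Since $a$ vanishes to infinite order on $\pa\mathcal A$, we obtain a test symbol $a_\theta$ with
\[
\|a-a_\theta\|_{(0)}\lesssim\theta A,\qquad\|a_\theta\|_{(1)}\lesssim A,\qquad\|\lambda\pa_\xi a_\theta\|_{(1)}\lesssim\theta^{-1}A .
\]
Lemma \ref{corr} gives
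\[
c^\nu a=c^\nu(a-a_\theta)+\mathfrak r\,a_\theta-b\,La_\theta+L(a_\theta b).
\]
We apply $\int_J\cE(\cdot)\,dt$ to each of the four terms.

By \eqref{triv}, the first is $O(\theta\nu^\sigma A)$. By \eqref{CV} and $\nu\le\lambda$, the second is
\[
O\big((\theta\nu^\sigma+\theta^{-C}\nu^{\sigma-\kappa/2})A\big).
\]
By Schur's test, the third is $O(\theta^{-C}\nu^{-9/20}A)$.

For the fourth, let $a'$ denote $a_\theta b$ or one of the symbols $\lambda\pa_{\xi_j}(a_\theta b)$. These are test symbols, and
\[
\|a'\|_{(0)}\lesssim\theta^{-C}\nu^{-9/20}A,\qquad\|a'\|_{(1)}\lesssim\theta^{-C}\nu^\sigma A .
\]
We apply \eqref{evol} to $a_\theta b$, and estimate the terms containing $c_0,\dots,c_n$ by \eqref{M}. This gives
\[
\Big|\int_J\cE(L(a_\theta b))\,dt\Big|\lesssim\theta^{-C}A\big(\nu^{-9/20}+\nu^{\sigma-\kappa}+\cM\,\nu^{\sigma/2-9/40}\big).
\]

Since $\sigma\ll\delta_1\ll\kappa$, all four terms are $O((1+\cM)A\nu^{-\delta_1/2})$. By the choice of $\nu_1$, their sum over $\nu>\nu_1$ is $O((1+\cM)\nu_0^{-\delta_1/2})$. Taking the supremum over $a$, $c$ and $J$, we conclude that
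\[
\cM\lesssim T^{1/2}\nu_0+(1+\cM)\,\nu_0^{-\delta_1/2}.
\]
As $\cM$ is finite, it remains to choose $\nu_0$ large and then $T$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{low}]
Apply \eqref{evol} on $[0,t]$, taking for $a$ the square of the symbol of $P_\lambda$. Then $La=0$ and $\cE(a)=\|P_\lambda z\|_2^2$. Both $a$ and $\lambda\pa_\xi a$ have norms $O(1)$. By \eqref{M} and \eqref{equiv},
\[
\|\pa v_\lambda(t)\|_2^2\lesssim\|\pa V(0)\|_2^2+(\cM+T^{1/2}+\lambda^{-\kappa})Y^2+\cF_\lambda Y .
\]
By Lemma \ref{absorb}, the coefficient of $Y^2$ is at most $\eta^2$ when $\lambda$ is large and $T$ is small. Also $\cF_\lambda Y\le\eta^2Y^2+\eta^{-2}\cF_\lambda^2$. This proves Proposition \ref{low}, and with it Proposition \ref{energy} and Theorem \ref{main}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AIT} A. Ai, M. Ifrim, D. Tataru. The time-like minimal surface equation in Minkowski space: low regularity solutions. Invent. Math. 235 (2024), 745--891.
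\bibitem{ACYu} X. An, H. Chen, S. Yu. Low-regularity local well-posedness for the elastic wave system. arXiv:2411.15886.
\bibitem{AZ} L. Andersson, H. Zhang. Well-posedness for rough solutions of the 3D compressible Euler equations. arXiv:2208.10132.
\bibitem{BC} H. Bahouri, J.-Y. Chemin. \'Equations d'ondes quasilin\'eaires et estimations de Strichartz. Amer. J. Math. 121 (1999), 1337--1377.
\bibitem{BG} I. Bailleul, M. Gubinelli. Unbounded rough drivers. Ann. Fac. Sci. Toulouse Math. 26 (2017), 795--830.
\bibitem{CV} A. P. Calder\'on, R. Vaillancourt. A class of bounded pseudo-differential operators. Proc. Nat. Acad. Sci. USA 69 (1972), 1185--1187.
\bibitem{DLMS} M. Disconzi, C. Luo, G. Mazzone, J. Speck. Rough sound waves in 3D compressible Euler flow with vorticity. Selecta Math. 28 (2022), Paper No. 41.
\bibitem{HKM} T. Hughes, T. Kato, J. Marsden. Well-posed quasi-linear second-order hyperbolic systems with applications to nonlinear elastodynamics and general relativity. Arch. Rational Mech. Anal. 63 (1977), 273--294.
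\bibitem{IT} M. Ifrim, D. Tataru. Local well-posedness for quasi-linear problems: a primer. Bull. Amer. Math. Soc. 60 (2023), 167--194.
\bibitem{KM} S. Klainerman, M. Machedon. Space-time estimates for null forms and the local existence theorem. Comm. Pure Appl. Math. 46 (1993), 1221--1268.
\bibitem{KR} S. Klainerman, I. Rodnianski. Improved local well-posedness for quasilinear wave equations in dimension three. Duke Math. J. 117 (2003), 1--124.
\bibitem{KRS} S. Klainerman, I. Rodnianski, J. Szeftel. The bounded $L^2$ curvature conjecture. Invent. Math. 202 (2015), 91--216.
\bibitem{L} H. Lindblad. Counterexamples to local existence for quasilinear wave equations. Math. Res. Lett. 5 (1998), 605--622.
\bibitem{MR} G. Moschidis, I. Rodnianski. On well-posedness for the timelike minimal surface equation. arXiv:2504.01244.
\bibitem{O} G. Ohlmann. Ill-posedness of a quasilinear wave equation in two dimensions for data in $H^{7/4}$. Pure Appl. Anal. 5 (2023), 507--540.
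\bibitem{Sh} J. Shatah. Normal forms and quadratic nonlinear Klein--Gordon equations. Comm. Pure Appl. Math. 38 (1985), 685--696.
\bibitem{ST} H. F. Smith, D. Tataru. Sharp local well-posedness results for the nonlinear wave equation. Ann. of Math. 162 (2005), 291--366.
\bibitem{T1} D. Tataru. Strichartz estimates for operators with nonsmooth coefficients and the nonlinear wave equation. Amer. J. Math. 122 (2000), 349--376.
\bibitem{T3} D. Tataru. Strichartz estimates for second order hyperbolic operators with nonsmooth coefficients III. J. Amer. Math. Soc. 15 (2002), 419--442.
\bibitem{T} D. Tataru. Nonlinear wave equations. Proceedings of the International Congress of Mathematicians (Beijing, 2002), Vol. III, 209--220.
\bibitem{W1} Q. Wang. A geometric approach for sharp local well-posedness of quasilinear wave equations. Ann. PDE 3 (2017), Paper No. 12.
\bibitem{W2} Q. Wang. Rough solutions of the 3-D compressible Euler equations. Ann. of Math. 195 (2022), 509--654.
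\bibitem{Z} H. Zhang. Improved local well-posedness in Sobolev spaces for two-dimensional compressible Euler equations. arXiv:2512.08581.
\end{thebibliography}
\end{document}
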